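\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ch}{\mathscr{C}}
\newcommand{\Pp}{\mathscr{P}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
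\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Deift's problem for (BO) with two frequencies]{Almost periodicity of the Benjamin--Ono flow for large quasi-periodic data with two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Deift's problem for the Benjamin--Ono equation
\[
\p_tu=\p_x(|D|u-u^2),\qquad u(0,x)=U(\omega x),\qquad x\in\R,
\]
for every Diophantine $\omega\in\R^2$ and every real $U\in C^\infty(\T^2)$, with no restriction on the size of $U$. The solution is global, stays bounded in every Sobolev space of the hull $\T^2$, and is Bohr almost periodic in time. Its time frequencies are explicit functions of the spectral gaps of the Lax operator. On the Hardy space of the hull, this operator is shown to have a uniformly localized eigenbasis, at all amplitudes and all energies. Both results come from the rank-one commutation relation between the Lax operator and the shift, applied to periodic approximants.
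\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:1}

We are concerned with real solutions of the Benjamin--Ono equation on the line,
\begin{equation}\label{BO}\tag{BO}
\p_tu=\p_x\bigl(|D|u-u^2\bigr),\qquad D=-i\p_x,
\end{equation}
whose initial datum is quasi-periodic with two frequencies: $u(0,x)=U(\omega x)$, where $U$ is a function on $\T^2=(\R/2\pi\Z)^2$. The vector $\omega\in\R^2$ is assumed Diophantine. That is, for some $c_0>0$ and $a\ge1$, the numbers $\xi_k:=\omega\cdot k$ satisfy
\begin{equation}\label{eq:dio}
|\xi_k|\ge c_0|k|^{-a},\qquad k\in\Z^2\setminus\{0\}.
\end{equation}
A function $u(t,x)=\U(t,\omega x)$ solves \eqref{BO} exactly when
\begin{equation}\label{eq:hull}
\p_t\U=\p_\omega\bigl(|D_\omega|\U-\U^2\bigr)\quad\text{on }\T^2,\qquad \p_\omega:=\omega\cdot\nabla,\quad D_\omega:=-i\p_\omega .
\end{equation}

Spatially periodic solutions are almost periodic in time. This is due to McKean--Trubowitz \cite{MT} for the KdV equation and to G\'erard--Kappeler \cite{GK} for \eqref{BO}. Deift \cite{Deift} asked, for KdV, whether this remains true for almost periodic data, and the question has since been taken up for the other integrable equations. For \eqref{BO} with quasi-periodic data, local well-posedness was proved by Aitzhan--Ambrose \cite{AA}. They single out the datum $\cos x+\cos\sqrt2x$, and they observe that the conservation laws do not control the Sobolev norms on the hull. Even global existence is recorded as an open problem in \cite{Wang1}. Our aim is to obtain both global existence and almost periodicity in time for all smooth $U$.

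\medskip
The Lax operator attached to $U$ acts on the Hardy space of the hull,
\[
L^2_+(\T^2):=\{F\in L^2(\T^2):\operatorname{supp}\widehat F\subset\Gamma\},\qquad \Gamma:=\{k\in\Z^2:\xi_k\ge0\},
\]
by $\mathcal L_UF:=D_\omega F-\Pi(UF)$, where $\Pi$ is the orthogonal projection onto this space. For $U=0$ its eigenvalues $\xi_k$ are dense in $[0,\infty)$. The first theorem says that every eigenfunction of $\mathcal L_0$ survives, however large $U$ is.

\begin{theorem}[Spectrum of the Lax operator; see \S\ref{ss:proofA}]\label{thm:A}
Let $\omega\in\R^2$ satisfy \eqref{eq:dio} and let $U\in C^\infty(\T^2;\R)$. Then $L^2_+(\T^2)$ has an orthonormal basis $(F_k)_{k\in\Gamma}$ with $\mathcal L_UF_k=\la(k)F_k$, such that:
\begin{enumerate}
\item[\textup{(i)}] $F_k$ has no zero and is homotopic to $e^{ik\cdot\Theta}$ as a map $\T^2\to\C\setminus\{0\}$. Moreover, $\sup_{k\in\Gamma}\|e^{-ik\cdot\Theta}F_k\|_{H^s(\T^2)}<\infty$ for every $s$.
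\item[\textup{(ii)}] There are gaps $\gamma(l)\ge0$, $l\in\Gamma\setminus\{0\}$, decaying faster than any power of $|l|$, with
\begin{equation}\label{eq:lambda}
\la(k)=\xi_k-\widehat U(0)-\sum_{\xi_l>\xi_k}\gamma(l).
\end{equation}
\end{enumerate}
\end{theorem}

The second theorem describes the dynamics in terms of these gaps. Set
\begin{equation}\label{eq:Omega}
\Omega(k):=\xi_k^2-2\widehat U(0)\,\xi_k-2\sum_{\xi_l>0}\min(\xi_k,\xi_l)\,\gamma(l),\qquad k\in\Gamma .
\end{equation}

\begin{theorem}[Almost periodicity of the flow; see \S\ref{ss:proofB}]\label{thm:B}
Let $\omega\in\R^2$ satisfy \eqref{eq:dio} and let $U\in C^\infty(\T^2;\R)$. Then \eqref{eq:hull} has a unique real solution $\U\in C(\R;H^3(\T^2))$ with $\U(0)=U$. Moreover:
\begin{enumerate}
\item[\textup{(i)}] For every $s$, the map $t\mapsto\U(t)$ is Bohr almost periodic with values in $H^s(\T^2)$. In particular, the orbit is precompact in $C^\infty(\T^2)$.
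\item[\textup{(ii)}] Each Fourier coefficient $\widehat\U(t,k)$ is an absolutely convergent series $\sum_jc_je^{it\varpi_j}$, where the $\varpi_j$ are finite integer combinations of the numbers \eqref{eq:Omega}.
\end{enumerate}
\end{theorem}

Restricting to the line $\Theta=\omega x$ answers Deift's question.

\begin{corollary}[Deift's problem]\label{cor:C}
Under the same assumptions, \eqref{BO} has a global smooth solution with datum $U(\omega x)$, which is a Bohr almost periodic function of $(t,x)\in\R^2$ together with all its derivatives. This applies to $A\cos x+B\cos\sqrt2x$ for all $A,B\in\R$.
\end{corollary}

\begin{remark}[Scope]
The proof uses in an essential way that there are two frequencies, and we make no claim for three or more. Uniqueness is proved among quasi-periodic solutions. One step argues by contradiction, so our constants are not effective.
\end{remark}

\smallskip
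\noindent\textbf{Strategy of the proof.}
We start from the mechanism by which Badreddine \cite{Bad} integrates the Calogero--Sutherland DNLS equation on the circle, and which goes back, for \eqref{BO}, to G\'erard--Kappeler \cite{GK}. In period $2\pi q$, the Lax operator $L$ and the shift $S$ satisfy $LS=S(L+1/q)$ up to an operator of rank one. This has two consequences. The eigenvalues of $L$ are $1/q$-separated, and the matrix of $S^*$ in the eigenbasis is of Cauchy type. The potential is recovered from the powers of this matrix, on which the flow acts only through phases. We use both consequences along the rational approximations $p/q$ of $\omega_2/\omega_1$, with bounds independent of $q$.

In Fourier variables, $\mathcal L_U$ acts on the half-lattice $\Gamma$. At a given energy it is a one-dimensional system, which extends along the boundary of $\Gamma$. For a rational slope this system has period $q$, and the separation of the eigenvalues says that its Floquet bands never come closer than $1/q$. In \S\ref{S:3} we deduce that no approximate eigenfunction has a nonzero velocity. Indeed, a state of extremal velocity travels without reflection. It would therefore give a periodic approximant a band that is a straight line, which is impossible because bands are periodic and cannot cross. This step is valid for every irrational slope, and it replaces the smallness assumption of perturbative methods.

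In \S\ref{S:4} we improve this qualitative statement scale by scale. Small velocity and separated bands force the bands to be exponentially flat, which gives a much smaller velocity at the next scale. In \S\ref{S:5} a descending induction makes the localization uniform, and a winding number locates the center of each eigenfunction. The Cauchy matrix is then a weighted shift plus a summable matrix. In \S\ref{S:6} we expand its powers over paths, which gives Sobolev bounds and almost periodic expansions that survive the limit $q\to\infty$.

\smallskip
\noindent\textbf{Related work and remarks.}
Besides \cite{AA}, the Cauchy problem for \eqref{BO} with quasi-periodic data was studied on finite time intervals by Papenburg \cite{Pap} and Wang \cite{Wang2}. For KdV, Damanik--Goldstein \cite{DG} and Binder--Damanik--Goldstein--Luki\'c \cite{BDGL} proved global existence and almost periodicity for \emph{small analytic} quasi-periodic data with Diophantine frequencies. Analogous theorems hold for the defocusing NLS \cite{FLLZ} and mKdV \cite{LL} equations. For general almost periodic data there are counterexamples, due to Chapouto--Killip--Vi\c{s}an \cite{CKV} for KdV and to Zhang \cite{Zhang} for NLS. We know of no earlier theorem, for any of these equations, that gives almost periodicity in time for all smooth data with a prescribed pair of independent frequencies.

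The boundary of $\Gamma$ produces a sawtooth potential. Theorem~\ref{thm:A} is thus related to the localization at all couplings proved by Jitomirskaya--Kachkovskiy \cite{JK} for nearest-neighbor operators with monotone potentials and almost every phase. For perturbative results, see \cite{KPS,Cao}. These theorems do not apply here: the system has infinite width, the hopping is large and of infinite range, and we need uniformity in the energy at one prescribed phase.

Several classical ideas enter the proof. Section~\ref{S:3} is inspired by the principle, due to Kotani and Remling (see \cite{Rem}), that extended states in one dimension are reflectionless. Measuring localization by the ratio of band width to level spacing is the criterion of Edwards--Thouless \cite{ET}. Section~\ref{S:4} uses Combes--Thomas weights \cite{CT}, resolvent patching as in multiscale analysis \cite{FS}, and Moser's smoothing device. The path expansion is in the spirit of Lieb--Robinson \cite{LR}, and it starts from G\'erard's explicit formula \cite{G}.

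\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{S:2} collects the periodic theory and introduces the half-lattice operators. Section~\ref{S:3} excludes ballistic transport, and Section~\ref{S:4} carries out the induction on scales. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{S:5} and~\ref{S:6}, respectively.

\section{Notation and preliminaries}\label{S:2}

Using the scaling $u\mapsto\mu u(\mu^2t,\mu x)$ and an automorphism of $\T^2$, we assume that $\omega=(1,\alpha)$ with $0<\alpha<1$. Measures on tori are normalized, inner products are linear in the first argument, and $\jp k:=1+|k|$ for $k\in\Z^2$. Constants $C,c>0$ may depend on $U$, on $\alpha$, and on regularity exponents that have been fixed. Those called \emph{absolute} depend on nothing.

Throughout, $p/q$ is a convergent of the continued fraction of $\alpha$, and $q'$ is the next denominator. Then $|\alpha-p/q|<1/(qq')$, and \eqref{eq:dio} gives $q'\le q^b$ for large $q$, where $b:=a+1$. The interval
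\[
B_q:=\{\beta\in\R:|\beta-p/q|\le q^{-2}\}
\]
contains $\alpha$ and all later convergents. We write $h:=1/q$.

\subsection{The periodic Lax operator}

On $\R/2\pi q\Z$ write $f=\sum_m\widehat f(m)e^{ihmx}$. Let $\Pi$ be the projection onto the Hardy space $L^2_+$ spanned by the modes $m\ge0$, and let $Sf:=e^{ihx}f$. For a smooth real potential $u$, the operator $L_u:=D-\Pi(u\,\cdot)$ on $L^2_+$ has eigenvalues $\la_0\le\la_1\le\cdots$ and an orthonormal basis of smooth eigenfunctions $f_n$. By the min--max principle, $|\la_n-hn|\le\|u\|_{L^\infty}$. The following facts are from \cite[\S\S2--3]{GK}, after rescaling.

\begin{proposition}[Commutation with the shift \cite{GK}]\label{prop:GK}
One has $L_uS=SL_u+hS-\ip{S\,\cdot}{u}1$. Consequently, for $n\ge1$ and $m\ge0$,
\begin{gather}
\gamma_n:=\la_n-\la_{n-1}-h\ge0,\label{eq:sep}\\
(\la_m-\la_{n-1}-h)\ip{Sf_{n-1}}{f_m}=-\ip{Sf_{n-1}}{u}\ip{1}{f_m}.\label{eq:cauchy}
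\end{gather}
Furthermore, $\la_n=hn-\widehat u(0)-\sum_{m>n}\gamma_m$ for all $n\ge0$.
\end{proposition}

\begin{theorem}[Explicit formula \cite{G}]\label{thm:G}
Let $u(t)$ be the global smooth $2\pi q$-periodic solution of \eqref{BO} with datum $u$, and set $M_t:=e^{it(h^2+2hL_u)}S^*$. There is a unitary operator $\W_t$ on $L^2_+$ such that
\[
L_{u(t)}=\W_tL_u\W_t^*,\qquad \W_t1=1,\qquad \W_t\Pi u=\Pi u(t),\qquad \W_t^*S^*\W_t=M_t .
\]
In particular, $\widehat{\W_tg}(m)=\ip{M_t^mg}{1}$ for all $g\in L^2_+$ and $m\ge0$.
\end{theorem}

For $q=1$ these identities are proved in \cite[\S2]{G}, with $\W_t$ the Lax propagator multiplied on the right by $e^{itL_u^2}$. The general case follows by scaling.

The next lemma rests on an identity of Bock--Kruskal type \cite{BK}.

\begin{lemma}[Winding number]\label{lem:wind}
If $|f_n|$ attains its minimum at $x_0$, then
\begin{equation}\label{eq:harnack}
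\int_\R\frac{|f_n(x_0+y)|^2-|f_n(x_0)|^2}{y^2}\,dy\le2\pi\,|f_n(x_0)|\,\|(1-\Pi)(uf_n)\|_{L^\infty}.
\end{equation}
The function $f_n$ has no real zero, and its winding number over a period is $n$.
\end{lemma}

\begin{proof}
Put $f=f_n$ and $g=(1-\Pi)(uf)$. Then $Df=(\la_n+u)f-g$, so that $D|f|^2=f\bar g-g\bar f$. The first term has only positive frequencies and the second only negative ones. Hence $|D||f|^2=2\re(f\bar g)$. Since $|D|\rho(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R(\rho(x)-\rho(x+y))y^{-2}dy$, we get \eqref{eq:harnack}. If $f(x_0)=0$, this inequality forces $f\equiv0$, which is absurd.

By \eqref{eq:sep}, the $n$-th eigenfunction of $L_{\sigma u}$ can be chosen to depend continuously on $\sigma\in[0,1]$ in $H^1$. It never vanishes, so its winding number is that of $e^{ihnx}$.
\end{proof}

\subsection{Half-lattice operators}

For $\beta,\tau\in\R$ let $\Lambda_{\beta,\tau}:=\{k\in\Z^2:k_1+\beta k_2+\tau\ge0\}$. Its \emph{row} $k_2=n$ is $\{k_1\ge-\lfloor\beta n+\tau\rfloor\}$. For a real $W\in C^\infty(\T^2)$, define a self-adjoint operator on $\ell^2(\Lambda_{\beta,\tau})$ by
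\[
H_{\beta,\tau}f(k):=(k_1+\beta k_2)f(k)-\sum_{l\in\Lambda_{\beta,\tau}}\widehat W(k-l)f(l).
\]
Thus $\mathcal L_U$ is $H_{\alpha,0}$ with $W=U$. A translation of $\Z^2$ changes $\tau$ and adds a constant to the operator. We denote by $K$ the multiplication by $k_2$, and by $\one_I$ the projection onto the rows $k_2\in I$. Sequences are extended by zero outside their half-lattice.

The following properties of Sturmian sequences are classical.

\begin{lemma}[Matching of rows]\label{lem:rows}
\textup{(a)} Let $\beta,\tilde\beta\in B_q$, let $\tilde\tau\in\R$, and let $I$ consist of at most $q$ consecutive integers. There is $\tau$ such that $\Lambda_{\beta,\tau}$ and $\Lambda_{\tilde\beta,\tilde\tau}$ have the same rows over $I$.

\textup{(b)} If $\lfloor q\tau+(q\alpha-p)n\rfloor=\lfloor q\tau\rfloor$, then $\Lambda_{\alpha,\tau}$ and $\Lambda_{p/q,\tau}$ have the same row $n$.
\end{lemma}

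\begin{proof}
Integers $(a_n)_{n\in I}$ have the form $\lfloor\beta n+\tau\rfloor$ for some $\tau$ if and only if $|a_n-a_m-\beta(n-m)|<1$ for all $n,m\in I$. These conditions compare $\beta$ with fractions of denominator less than $q$, and $B_q$ contains no such fraction. This proves (a). Part (b) follows from $\lfloor pn/q+t\rfloor=\lfloor(pn+\lfloor qt\rfloor)/q\rfloor$.
\end{proof}

\subsection{Floquet decomposition}\label{ss:floquet}

Let $\beta=p/q$. Every $\Lambda_{\beta,\tau}$ is then a translate of $\Lambda_{\beta,0}$. Identify $\ell^2(\Lambda_{\beta,0})$ with a subspace of $L^2(\T^2)$, and restrict functions to the closed leaves $x\mapsto(x,\theta+\beta x)$, $x\in\R/2\pi q\Z$. This writes $H_{\beta,0}$ as a direct integral, over $\theta\in[0,2\pi h]$, of the periodic Lax operators
\[
L_\theta:=L_{w_\theta},\qquad w_\theta(x):=W(x,\theta+\beta x).
\]
The translation $\mathcal T$ of the lattice by $(-p,q)$ commutes with $H_{\beta,0}$ and acts as $e^{iq\theta}$. A translation in $x$ conjugates $L_{\theta+2\pi h}$ to $L_\theta$. Therefore the \emph{bands} $\la_n(\theta)$ satisfy
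\begin{equation}\label{eq:bands}
\la_n(\theta+2\pi h)=\la_n(\theta),\qquad|\la_n'(\theta)|\le\|\p_2W\|_{L^\infty},\qquad\la_{n+1}(\theta)-\la_n(\theta)\ge h .
\end{equation}
Let $P_n(\theta)$ be the $n$-th eigenprojection of $L_\theta$, and let $\Pb_n$ be its direct integral. If $I$ consists of $q$ consecutive integers, then $k\mapsto qk_1+pk_2$ maps the rows over $I$ bijectively onto $\N_0$. So for a decomposable operator $A\ge0$, the trace of $\one_IA\one_I$ is the average of the traces of the fibers. In particular,
\begin{equation}\label{eq:trace}
\Tr(\one_I\Pb_n\one_I)=1 .
\end{equation}

\section{Absence of ballistic transport}\label{S:3}

In this section $W=U$, and only the irrationality of $\alpha$ is used. The \emph{velocity} $V:=i[H_{\beta,\tau},K]$ is the bounded self-adjoint operator with kernel $i(k_2-l_2)\widehat U(k-l)$. Set
\[
v_+:=\lim_{\eps\downarrow0}\ \sup\bigl\{\ip{Vf}{f}:\ \tau,E\in\R,\ \|f\|=1,\ \|(H_{\alpha,\tau}-E)f\|\le\eps\bigr\},
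\]
and define $v_-$ in the same way with an infimum.

\begin{theorem}[Vanishing of the velocity]\label{thm:v}
One has $v_+=v_-=0$.
\end{theorem}

Until the end of the section we suppose, for a contradiction, that some $v\in\{v_+,v_-\}$ is nonzero.

\subsection{Frames and channels}

Fix a free ultrafilter on $\N$. Limits in $\nu$, and the words ``almost all $\nu$'', refer to it. A \emph{frame} is a sequence $(\beta_\nu,\tau_\nu,E_\nu,R_\nu)$, where the lengths $R_\nu\in\N$ tend to infinity. It is an \emph{$\alpha$-frame} if $\beta_\nu=\alpha$. It is \emph{periodic} if $\beta_\nu=p_\nu/q_\nu$ is a convergent and $R_\nu=q_\nu$. We usually omit $\nu$ and write $H=H_{\beta,\tau}$.

Let $\mathfrak h$ be the space of bounded sequences $f_\nu\in\ell^2(\Lambda_{\beta_\nu,\tau_\nu})$ modulo null sequences, with the limiting inner product. A function $\chi\in C_c^\infty(\R)$ acts as $\chi(K/R)$, and we denote this operator by $\chi$ again. With $w:=(1+|K|/R)^{-1}$, Taylor's formula and Schur's test give
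\begin{equation}\label{eq:comm}
\bigl\|(R[H,\chi]+i\chi'V)w^{-1}\bigr\|+\bigl\|[V,\chi]w^{-1}\bigr\|\le C_\chi/R .
\end{equation}
Indeed, these kernels vanish unless $k_2/R$ or $l_2/R$ lies in $\operatorname{supp}\chi$, and then $1+|l_2|/R\le C_\chi\jp{k-l}$. The same kernel estimates hold on all of $\Z^2$.

For $f,g\in\mathfrak h$, write $f\leadsto g$ if $f$ has a representative $(f_\nu)$ such that $R(H-E)f_\nu$ is a bounded sequence representing $g$. This relation is linear. It is also symmetric: if $f\leadsto g$ and $\tilde f\leadsto\tilde g$, then $\ip g{\tilde f}=\ip f{\tilde g}$.

\begin{definition}[Channel]
A \emph{channel} on an open interval $J\subset\R$ is a linear map $\Psi:C_c^\infty(J)\to\mathfrak h$ such that
\[
\Psi(\psi\chi)=\psi\Psi(\chi)\qquad\text{and}\qquad\Psi(\chi)\leadsto-iv\Psi(\chi')
\]
for all $\chi\in C_c^\infty(J)$ and $\psi\in C_c^\infty(\R)$. The vector space of channels on $J$ is denoted by $\Ch(J)$.
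\end{definition}

Let $\Psi_1,\Psi_2\in\Ch(J)$. By the first property, $\ip{\Psi_1(\chi)}{\Psi_2(\psi)}=\mu(\chi\bar\psi)$ for a linear form $\mu$ on $C_c^\infty(J)$. By the second property, the symmetry of $\leadsto$ and $v\ne0$, this form vanishes on derivatives. Hence there is a number $(\Psi_1,\Psi_2)$ with
\begin{equation}\label{eq:flux}
\ip{\Psi_1(\chi)}{\Psi_2(\psi)}=(\Psi_1,\Psi_2)\int\chi\bar\psi\,dx .
\end{equation}
This makes $\Ch(J)$ an inner product space, and \emph{restriction to a subinterval is isometric}.

Two channels on overlapping intervals that agree on the overlap can be glued by a partition of unity. We may also translate the lattices by $O(R_\nu)$ rows, adjusting $\tau_\nu$ and $E_\nu$, and replace $R_\nu$ by comparable lengths. Channels are then carried to channels, with the same $v$, by an affine change of the variable $x$.

\begin{lemma}[Existence]\label{lem:exist}
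For any lengths $R_\nu\to\infty$, there is an $\alpha$-frame with these lengths for which $\Ch(\R)\ne\{0\}$.
\end{lemma}

\begin{proof}
For each $\nu$ choose $\tau$, $E$ and a unit vector $f$ such that $\|(H-E)f\|\le R^{-2}$ and $\ip{Vf}f\to v$. Let $\phi$ be any bounded sequence with $\|(H-E)\phi\|\to0$. Since $v$ is extremal, $\lim\ip{(V-v)(f+z\phi)}{f+z\phi}$ does not change sign for $z\in\C$. It vanishes at $z=0$, and so
\begin{equation}\label{eq:EL}
\ip{(V-v)f}{\phi}\to0 .
\end{equation}
Put $\eta=R^{-1/2}$ and $g=(H-E-i\eta)^{-1}(V-v)f$. We apply \eqref{eq:EL} to $\phi=\eta^2((H-E)^2+\eta^2)^{-1}(V-v)f$ and obtain $\|\eta g\|\to0$. Therefore the three vectors
\[
e_1=R(H-E)f,\qquad e_2=(V-v)f-(H-E)g,\qquad e_3=g/R
\]
have norm at most $\eps$, for some positive sequence $\eps=\eps_\nu\to0$.

Next we select a location. For $c\in\Z$ let $w_c=(1+|K-c|/R)^{-1}$. Then $\sum_cw_c^2\le3R$ and $\sum_c\one_{[c,c+R)}=R$. Summing over $c$, we see that there is a $c$ with
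\[
\|w_cf\|^2+\eps^{-2}\sum_{i=1}^3\|w_ce_i\|^2\le13\,\|\one_{[c,c+R)}f\|^2 .
\]
Translate this $c$ to $0$, and multiply $f,g,e_i$ by a common factor so that $\|\one_{[0,R)}f\|=1$. Now $\|wf\|$ is bounded and $\|we_i\|\to0$.

Let $\Psi(\chi)$ be the class of $\chi f$. Then $\Psi\neq0$. This class is also represented by $\chi f+i\chi'e_3$, and by \eqref{eq:comm},
\begin{align*}
R(H-E)(\chi f+i\chi'e_3)&=\chi e_1+R[H,\chi]f+i\chi'\bigl((V-v)f-e_2\bigr)+iR[H,\chi']e_3\\
&=-iv\chi'f+o(1).
\end{align*}
Thus $\Psi$ is a channel.
\end{proof}

\begin{lemma}[Transplantation]\label{lem:transplant}
Let $(\beta,\tau,E,R)$ and $(\tilde\beta,\tilde\tau,E,R)$ be frames such that $\kappa:=\lim R^2(\tilde\beta-\beta)$ is finite. Suppose that, for each compact $J'\subset J$, the two half-lattices have the same rows over $RJ'$ for almost all $\nu$. Then the two spaces $\Ch(J)$ are isomorphic.
\end{lemma}

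\begin{proof}
Elements of $\mathfrak h$ supported in a compact subset of $J$ make sense in both frames. Let $f\leadsto g$ in the first frame, with $f,g$ of this kind. Choose $\psi\in C_c^\infty(J)$ equal to $1$ near their supports. Then
\[
R(\tilde H-E)\psi f_\nu=\psi R(H-E)f_\nu+R(\tilde\beta-\beta)K\psi f_\nu+Z_\nu f_\nu ,
\]
where $Z_\nu$ has kernel $R\,\widehat U(k-l)\bigl(\psi(k_2/R)-\psi(l_2/R)\bigr)$. By \eqref{eq:comm}, $\|Z_\nu f_\nu\|\le C\|\psi'f_\nu\|+o(1)\to0$. Hence $f\leadsto g+\kappa xf$ in the second frame.

It follows that, if $\Psi$ is a channel of the first frame, then $\chi\mapsto\Psi(e^{-i\kappa x^2/(2v)}\chi)$ is a channel of the second. Exchanging the frames gives the inverse map.
\end{proof}

\begin{lemma}[Bounded multiplicity]\label{lem:dim}
The dimension of $\Ch((0,\frac13))$ is bounded uniformly over all periodic frames.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty((0,\frac13))$ with $\int|\chi|^2=1$, and put $A=2|v|\|\chi'\|_{L^2}$. Let $Q$ be the spectral projection of $q(H-E)$ on $[-A,A]$. By \S\ref{ss:floquet} and the separation in \eqref{eq:bands}, $\Tr(\one_{[0,q)}Q\one_{[0,q)})\le2A+1$.

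Let $\Psi_1,\dots,\Psi_r$ be orthonormal channels. By \eqref{eq:flux}, the vectors $\Psi_i(\chi)$ are orthonormal. They are fixed by $\one_{[0,q)}$, and they have representatives $g_i$ with $\lim\|q(H-E)g_i\|=A/2$. Hence $\lim\|Qg_i\|^2\ge\frac34$, and $\frac34r\le2A+1$.
\end{proof}

\subsection{A channel on the whole line}

\begin{proposition}\label{prop:global}
There is a periodic frame with $\Ch(\R)\ne\{0\}$.
\end{proposition}

\begin{proof}
In a periodic frame, $\mathcal T$ identifies $\Ch(J)$ with $\Ch(J+1)$. It suffices to find such a frame and an interval $J$, of length greater than $1$, with
\begin{equation}\label{eq:goal}
0<\dim\Ch(J)=\dim\Ch(J\cap(J+1))<\infty .
\end{equation}
Indeed, the restrictions from $J+m$ and from $J+m+1$ to their intersection are then bijective for all $m\in\Z$. So every channel on $J$ extends to $\R$ by successive gluing.

\emph{Case 1: the partial quotients of $\alpha$ are unbounded.} Choose convergents with $q'/q\to\infty$, and apply Lemma~\ref{lem:exist} with $R=q$. The function $n\mapsto q\tau+(q\alpha-p)n$ is monotone and varies by less than $1$ on $[-q'/2,q'/2]$. Its integer part is therefore constant on $[0,q'/2]$ or on $[-q'/2,0]$, and one of these alternatives holds for almost all $\nu$. By Lemmas~\ref{lem:rows}(b) and~\ref{lem:transplant}, the periodic frame $(p/q,\tau,E,q)$ has a nonzero channel on a half-line $J$. Since $J\cap(J+1)$ is an integer translate of $J$, Lemma~\ref{lem:dim} gives \eqref{eq:goal}.

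\emph{Case 2: the partial quotients are bounded.} Let $r$ be the maximum of $\dim\Ch((0,\frac13))$ over all periodic frames. Lemmas~\ref{lem:exist}, \ref{lem:rows}(a) and~\ref{lem:transplant} show that $r\ge1$. Take a periodic frame of length $q$ that attains $r$. Transplanting once more, we obtain an $\alpha$-frame $(\alpha,\tau,E,q)$ with $\dim\Ch((0,\frac13))=r$.

We pass to an earlier convergent $\tilde p/\tilde q$. Of any two consecutive convergents, one satisfies $\tilde q'\ge\frac32\tilde q$. So, given a small $\eta>0$, we can choose one with this property and with $c\eta q\le\tilde q\le\eta q$. Since the partial quotients are bounded, the points $\tau+\alpha n$, $1\le n\le C\tilde q$, meet every arc of $\R/\Z$ of length $1/(9\tilde q)$. Hence there is $n_0\in[1,C\tilde q]$ such that the fractional part of $\tilde q(\tau+\alpha n_0)$ lies in $(0,\frac19)$ if $\alpha>\tilde p/\tilde q$, and in $(\frac89,1)$ otherwise.

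For $0\le n\le\frac43\tilde q$ we have $|\tilde q\alpha-\tilde p|\,n\le\frac89$. By Lemma~\ref{lem:rows}(b), the half-lattices with phase $\tau+\alpha n_0$ and slopes $\alpha$ and $\tilde p/\tilde q$ have the same rows over $[0,\frac43\tilde q]$. Fix $\eta$ so small that $n_0+\frac43\tilde q<q/4$. Translate by $n_0$ rows, change the length to $\tilde q$, and apply Lemma~\ref{lem:transplant}. We get a periodic frame in which
\[
r\le\dim\Ch((0,\tfrac43))\le\dim\Ch((1,\tfrac43))=\dim\Ch((0,\tfrac13))\le r .
\]
This is \eqref{eq:goal} for $J=(0,\frac43)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:v}]
Work in the frame of Proposition~\ref{prop:global}. The space $\Ch(\R)$ is finite-dimensional, and translation acts isometrically on it. So there are a unit channel $\Psi$ and $\varphi_0\in\R$ with
\[
\mathcal T\Psi(\chi)=e^{i\varphi_0}\Psi(\chi(\cdot-1)).
\]
For $\kappa\in\R$ take $\chi(x)=A^{-1/2}e^{i\kappa x}\chi_0(x/A)$, where $\chi_0\in C_c^\infty(\R)$, $\int|\chi_0|^2=1$ and $A$ is large. By \eqref{eq:flux}, $\Psi(\chi)$ has a representative $g$ with $\lim\|g\|=1$ and
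\[
\lim\|(\mathcal T-e^{i(\varphi_0-\kappa)})g\|+\lim\|(q(H-E)-v\kappa)g\|\le C/A .
\]
By \eqref{eq:bands}, the joint spectrum of $\mathcal T$ and $q(H-E)$ is a union of curves $\{(e^{i\varphi},\mu_n(\varphi))\}$. The functions $\mu_n$ depend on $\nu$, but they are $2\pi$-periodic, uniformly Lipschitz, and satisfy $\mu_{n+1}-\mu_n\ge1$.

Fix a large integer $N$ and put $\kappa_j=2\pi j/N$. Taking $A$ large, the spectral theorem yields, for almost all $\nu$, indices $n_j$ with
\[
|\mu_{n_j}(\varphi_0-\kappa_j)-v\kappa_j|\le1/N,\qquad0\le j\le N .
\]
Then $\mu_{n_j}$ and $\mu_{n_{j+1}}$ differ by at most $C/N<1$ at the point $\varphi_0-\kappa_j$. Hence all the $n_j$ are equal. Comparing $j=0$ with $j=N$ and using periodicity, we find $2\pi|v|\le2/N$. For large $N$ this contradicts $v\ne0$.
\end{proof}

\section{Induction on scales}\label{S:4}

Let $U_m$ be the part of $U$ made of the Fourier modes with $|k_2|\le m$. For $W=U_m$ and $y\in\C$, let $H_{\beta,\tau}(y)$ be the operator obtained by replacing $\widehat W(k)$ with $e^{yk_2}\widehat W(k)$. It is entire in $y$, and it is unitarily equivalent to $H_{\beta,\tau}(\re y)$. By analytic continuation from imaginary $y$, in any strip $|\re y|\le y_0$ where its resolvent exists, the kernel of the resolvent is that of $(H_{\beta,\tau}-z)^{-1}$ multiplied by $e^{y(k_2-l_2)}$.

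\begin{definition}
Let $1\le m\le\ell$ and $T>0$. We say that $\Pp_\beta(m,\ell,T)$ holds if, for $W=U_m$,
\begin{equation}\label{eq:P}
\|(H_{\beta,\tau}(y)-z)^{-1}\|\le2T\qquad\text{whenever }\tau\in\R,\ |\re y|\le1/\ell,\ |\im z|=1/T .
\end{equation}
\end{definition}

Informally, states move by at most $\ell$ rows in time $T$. The property becomes weaker as $\ell$ increases.

\subsection{Resolvent estimates}

\begin{lemma}[Initial scale]\label{lem:init}
For each $\delta>0$, the property $\Pp_\alpha(\delta q,\delta q,100q)$ holds for all large $q$.
\end{lemma}

\begin{proof}
Put $\ell=\delta q$ and $T=100q$, and let $H$ and $V$ be the untruncated operators of \S\ref{S:3}. For real $|y|\le1/\ell$ we have $H_{\alpha,\tau}(y)=H+iyV+O(\ell^{-2})$ in norm. Suppose that $\|f\|=1$ and $\|(H_{\alpha,\tau}(y)-z)f\|<1/(2T)$. Then $\|(H-\re z)f\|\to0$ as $q\to\infty$, so $\ip{Vf}f=o(1)$ by Theorem~\ref{thm:v}, uniformly in $\tau,y,z$. Taking imaginary parts, we get
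\[
\frac1{2T}>\bigl|\im\ip{(H_{\alpha,\tau}(y)-z)f}{f}\bigr|\ge\frac1T-\frac{o(1)}\ell ,
\]
which is false for large $q$. The adjoint operator obeys the same lower bound, and \eqref{eq:P} follows.
\end{proof}

\begin{lemma}[Interpolation]\label{lem:interp}
\textup{(a)} If \eqref{eq:P} holds with $AT$ in place of $2T$, where $A\ge2$, then $\Pp_\beta(m,\ell\log_2A,T)$ holds.

\textup{(b)} $\Pp_\beta(m,\ell,T)$ implies $\Pp_\beta(m,2\ell\tilde T/T,\tilde T)$ for all $\tilde T\ge T$.

\textup{(c)} If $4e^2T\sum_{|k_2|>m}|\widehat U(k)|\le1$, then $\Pp_\beta(m,\ell,T)$ implies $\Pp_\beta(\tilde\ell,\tilde\ell,T)$ for all $\tilde\ell\ge2\ell$.
\end{lemma}

\begin{proof}
For $\re y=0$ the resolvent is bounded by $T$. The three lines theorem bounds it by $A^{\ell|\re y|}T$, which gives (a).

For (b), put $\sigma=T/\tilde T$. If $|\re y|\le\sigma/(2\ell)$, the resolvent at $E\pm i/T$ is bounded by $2^{\sigma/2}T\le(1+\sigma/2)T$. The point $E\pm i/\tilde T$ lies at distance $(1-\sigma)/T$. There the Neumann series gives the bound
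\[
\frac{(1+\sigma/2)T}{1-(1-\sigma)(1+\sigma/2)}\le2\tilde T .
\]

For (c), let $|\re y|\le2/\tilde\ell$. Replacing $U_m$ by $U_{\tilde\ell}$ changes the operator by at most $1/(4T)$ in norm. So the new resolvent is bounded by $4T$, and (a) applies.
\end{proof}

\begin{lemma}[Change of slope]\label{lem:transfer}
There are an absolute constant $C_1\ge1$ and a constant $c_1=c_1(U)>0$ with the following property. Let $\beta,\tilde\beta\in B_q$, and let $w$ be an integer with
\[
2\ell\le w\le q/5,\qquad wT|\beta-\tilde\beta|+\frac Tw\,e^{-w/(4\ell)}\le c_1 .
\]
Then $\Pp_\beta(m,\ell,T)$ implies $\Pp_{\tilde\beta}(m,C_1\ell,T)$.
\end{lemma}

\begin{proof}
Fix a real $|y|\le1/(2\ell)$, a point $z$ with $|\im z|=1/T$, and $\tilde H=H_{\tilde\beta,\tilde\tau}(y)$. Partition $\Z$ into intervals $I_j$ of $w$ integers, and pick $n_j\in I_j$. Let $\chi_j(K)$ be a $1/w$-Lipschitz cutoff, equal to $1$ within distance $w$ of $I_j$ and to $0$ at distance $2w$ or more. By Lemma~\ref{lem:rows}(a), some $\Lambda_{\beta,\tau_j}$ has the same rows as $\Lambda_{\tilde\beta,\tilde\tau}$ over the support of $\chi_j$. Put
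\[
H_j=H_{\beta,\tau_j}(y)+(\tilde\beta-\beta)n_j,\qquad G_j=(H_j-z)^{-1},\qquad G=\sum_j\chi_jG_j\one_{I_j}.
\]
The supports of the $\chi_j$ overlap at most five times, so $\|G\|\le2\sqrt5\,T$. Moreover,
\[
(\tilde H-z)G=1+\sum_j\bigl((\tilde\beta-\beta)(K-n_j)\chi_j+Z_j\bigr)G_j\one_{I_j},
\]
where $Z_j$ has kernel $e^{y(k_2-l_2)}\widehat{U_m}(k-l)(\chi_j(k_2)-\chi_j(l_2))$.

We have $\|Z_j\|\le C/w$. As $m\le w/2$, the operator $Z_j$ involves only rows whose distance to $I_j$ lies between $w/2$ and $3w$. By \eqref{eq:P} at $y\pm1/(2\ell)$, the part of $G_j\one_{I_j}$ that lands in these rows has norm at most $4Te^{-w/(4\ell)}$. By bounded overlap, the last sum has norm at most $Cc_1\le\frac12$, if $c_1$ is small.

Thus $\tilde H-z$ has a right inverse of norm at most $9T$. The same holds for its adjoint, so $\tilde H-z$ is invertible. We conclude by Lemma~\ref{lem:interp}(a).
\end{proof}

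The gain in the induction comes from the separation of the bands.

\begin{lemma}[Flat bands]\label{lem:flat}
Suppose that $\Pp_{p/q}(m,\ell,100q)$ holds, with $\ell\le q$. There is an absolute constant $C_2\ge1$ such that, for $W=U_m$ and all $n$,
\begin{alignat}{2}
\|e^{yK}\Pb_ne^{-yK}\|&\le200&\qquad&\text{for }|y|\le1/(6\ell),\label{eq:Pdecay}\\
|\la_n(\theta)-\la_n(0)|&\le C_2h\,e^{-q/(12\ell)}&&\text{for }|\im\theta|\le1/(12\ell).\label{eq:flat}
\end{alignat}
Moreover, $\Pp_{p/q}(m,C_2\ell,T)$ holds whenever $100q\le T\le q\,e^{q/(12\ell)}/(2C_2)$.
\end{lemma}

\begin{proof}
Let $T_0=100q$. The fibers of $H_{p/q,0}(y)$ are the operators $L_{\theta-iy}$. So $G_\theta(z):=(L_\theta-z)^{-1}$ is bounded by $2T_0$ for $|\im\theta|\le1/\ell$ and $|\im z|=1/T_0$. For real $\theta$, Cauchy's estimate gives $\|\p_\theta G_\theta(z)\|\le2T_0\ell$. The $n$-th diagonal entry of this derivative, in the eigenbasis of $L_\theta$, is $-\la_n'(\theta)(\la_n(\theta)-z)^{-2}$. Taking $\re z=\la_n(\theta)$, we get $|\la_n'|\le2\ell/T_0\le1/50$. By periodicity,
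\begin{equation}\label{eq:narrow}
|\la_n(\theta)-\la_n(0)|\le h/8,\qquad\theta\in\R .
\end{equation}

Let $E\in\R$ be at distance at least $3h/8$ from all the $\la_n(0)$. For real $\theta$ we have $\|G_\theta(E+i/T_0)\|\le4q$. By the three lines theorem, this norm is at most $4q\cdot50^{1/6}\le8q$ for $|\im\theta|\le1/(6\ell)$. For such $\theta$, a Neumann series gives $\|G_\theta(z)\|\le16q$ when $\re z=E$ and $|\im z|\le1/T_0$.

Consider the rectangles $Q_n=\{|\re z-\la_n(0)|\le3h/8,\ |\im z|\le1/T_0\}$. They are disjoint by \eqref{eq:bands}, and we have shown that $\|G_\theta\|\le200q$ on $\p Q_n$ for $|\im\theta|\le1/(6\ell)$. Hence $P_n(\theta)$ extends holomorphically to this strip, as a Riesz projection of rank one. The eigenvalue $\la_n(\theta)\in Q_n$ is holomorphic and $2\pi h$-periodic there. By the maximum principle,
\begin{equation}\label{eq:pole}
\|(\la_n(\theta)-z)G_\theta(z)\|\le200,\qquad z\in Q_n .
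\end{equation}
Letting $z\to\la_n(\theta)$ gives \eqref{eq:Pdecay}. The coefficient of $e^{ijq\theta}$ in the Fourier series of $\la_n(\theta)-\la_n(0)$ is bounded by $he^{-|j|q/(6\ell)}$, which gives \eqref{eq:flat}.

Finally, let $|\im\theta|\le1/(12\ell)$ and $|\im z|=1/T$, with $T$ in the stated range. Then $|\im\la_n(\theta)|\le1/(2T)$. So $\|G_\theta(z)\|\le400T$ inside the rectangles, by \eqref{eq:pole}, while $\|G_\theta(z)\|\le16q$ outside. Apply Lemma~\ref{lem:interp}(a) and enlarge $C_2$.
\end{proof}

\subsection{The iteration}

\begin{lemma}[One step]\label{lem:step}
There are an absolute constant $C_0\ge1$ and $\delta_*=\delta_*(U)>0$ such that the following holds for $\delta\le\delta_*$. The property $\Pp_\alpha(m,\delta q,100q)$ implies $\Pp_{p/q}(m,C_1\delta q,100q)$, and it implies $\Pp_\alpha(m,C_0\delta q,T)$ whenever
\[
100q\le T\le\min\bigl(\delta^{-1/4}q',\ q\exp(\delta^{-1/4})\bigr).
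\]
\end{lemma}

\begin{proof}
Take $w=\lfloor\sqrt\delta\,q\rfloor$. For $T$ in the stated range and $\ell\le C_1C_2\delta q$, we have
\[
wT|\alpha-p/q|\le\delta^{1/4},\qquad\frac Tw\,e^{-w/(4\ell)}\le2\delta^{-1/2}\exp\bigl(\delta^{-1/4}-c\delta^{-1/2}\bigr).
\]
So Lemma~\ref{lem:transfer} applies in both directions when $\delta$ is small. Use it from $\alpha$ to $p/q$ at time $100q$. Then use Lemma~\ref{lem:flat}, whose range of times contains ours for small $\delta$. Finally, transfer back to $\alpha$ at time $T$. This gives the claim with $C_0=C_1^2C_2$.
\end{proof}

\begin{proposition}[Subpolynomial localization]\label{prop:scales}
For each $\eps\in(0,\frac12)$ there are convergents $\beta_j=p_j/q_j$ and numbers $\ell_j$, $j\ge0$, such that
\[
2q_j\le q_{j+1}\le q_j^{2b},\qquad q_j^\eps\le\ell_j\le Cq_j^\eps,\qquad C_1\ell_j\le q_j,
\]
and such that $\Pp_{\beta_j}(\ell_j,C_1\ell_j,100q_j)$ holds for all $j$.
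\end{proposition}

\begin{proof}
Let $A=(4C_0^2)^{1/\eps}$. We choose $\delta_0$ small in terms of $A$, $b$ and $U$, and then a denominator $q_0$ large in terms of all of these. Let $q_{j+1}$ be the first denominator that is at least $Aq_j$. Then $q_{j+1}\le(Aq_j)^b\le q_j^{2b}$. Define
\begin{equation}\label{eq:rec}
\delta_{j+1}=\max\bigl(\delta_j(q_j/q_{j+1})^{1-\eps},\ \delta_j^{4b}\bigr),\qquad\ell_j=\delta_jq_j .
\end{equation}
The sequence $\delta_j$ decreases. The sequence $\ell_jq_j^{-\eps}$ is nondecreasing, and it is at least $1$ if $q_0$ is large.

We prove $\Pp_\alpha(\ell_j,\ell_j,100q_j)$ by induction. The case $j=0$ is Lemma~\ref{lem:init}. Let $q_-$ be the denominator preceding $q_{j+1}$, so that $q_j\le q_-<Aq_j$. Lemma~\ref{lem:step} at $q_j$ gives $\Pp_\alpha(\ell_j,C_0\ell_j,100q_-)$. Put $\delta_-=C_0\ell_j/q_-\le C_0\delta_j$. The same lemma at $q_-$ gives $\Pp_\alpha(\ell_j,C_0^2\ell_j,T)$ for
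\[
T=\min\bigl(100q_{j+1},\ q_-\exp(\delta_-^{-1/4})\bigr).
\]
By Lemma~\ref{lem:interp}(b), $\Pp_\alpha(\ell_j,\ell,100q_{j+1})$ holds with
\[
\ell=\max\bigl(2C_0^2\ell_j,\ 200C_0\delta_-\exp(-\delta_-^{-1/4})\,q_{j+1}\bigr).
\]
Our choices of $A$ and $\delta_0$ ensure that $2\ell\le\ell_{j+1}$. Since $q_{j+1}\le\ell_j^{2b/\eps}$ and $U$ is smooth, Lemma~\ref{lem:interp}(c) applies when $q_0$ is large. This closes the induction, and Lemma~\ref{lem:step} gives the property at $\beta_j$.

It remains to bound $\ell_j$ from above. Write $\delta_j=q_j^{-\sigma_j}$, where $0<\sigma_j\le1-\eps$. If the maximum in \eqref{eq:rec} is the first term, then $\sigma_{j+1}\ge\sigma_j$. Otherwise $\sigma_{j+1}\ge2\sigma_j$. The second case can therefore occur only finitely often, and $\ell_jq_j^{-\eps}$ is eventually constant.
\end{proof}

\section{Uniform localization of the eigenbasis}\label{S:5}

Fix $s\ge a+4$, and apply Proposition~\ref{prop:scales} with
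\[
\eps:=\frac1{8b(s+3)} .
\]
We write $H_j$ for any of the operators $H_{\beta_j,\tau}$ with $W=U_{\ell_j}$. Lemma~\ref{lem:flat} applies to them. From now on, constants do not depend on the scale or on the band index.

\subsection{Localized vectors in a band}

\begin{lemma}[Quasi-modes cannot split]\label{lem:rigid}
Let $f$ be a unit vector supported in $q_j$ consecutive rows, with $\|(H_j-E)f\|\le\eta/q_j$ for some $E\in\R$. Suppose that $n_*\in\Z$ satisfies $\|\one_{K\le n_*}f\|\ge\frac12$ and $\|\one_{K\ge n_*}f\|\ge\frac12$. Then
\[
\|\one_{|K-n_*|>R}f\|\le C\bigl(\eta+e^{-cR/\ell_j}\bigr),\qquad R>0 .
\]
\end{lemma}

\begin{proof}
We may assume $\eta\le1$. By \eqref{eq:bands} and \eqref{eq:narrow}, at most one band is at distance less than $3/(8q_j)$ from $E$. So $\|(1-\Pb_n)f\|\le3\eta$ for some $n$.

Let $I$ be the given set of rows and $A=\one_I\Pb_n\one_I$. This operator is nonnegative and has trace $1$ by \eqref{eq:trace}. Also $\|Af-f\|\le3\eta$, so its compression to $f^\perp$ has trace at most $3\eta$. Hence $\|A-\ip{\cdot}ff\|\le C\eta$. On the other hand, \eqref{eq:Pdecay} gives $\|\one_{K>n_*+R}A\one_{K\le n_*}\|\le200e^{-cR/\ell_j}$. Therefore
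\[
\|\one_{K>n_*+R}f\|\,\|\one_{K\le n_*}f\|\le C\eta+200e^{-cR/\ell_j}.
\]
The other side is symmetric.
\end{proof}

Now let $J$ be large. Write $\beta=p/q=\beta_J$ and $W=U_{\ell_J}$, and take $\tau=0$ in $H_J$. We view vectors in $\ell^2(\Lambda_{\beta,0})$ as functions on $\T^2$.

\begin{proposition}[Uniform localization]\label{prop:ULE}
Let $k\in\Z^2$ and suppose that $n:=qk_1+pk_2\ge0$. There is a unit vector $F\in\Ran\Pb_n$, homotopic to $e^{ik\cdot\Theta}$, such that
\begin{equation}\label{eq:ULE}
\sum_l\jp{l-k}^s|\widehat F(l)|\le C,\qquad\min_{\T^2}|F|\ge c .
\end{equation}
\end{proposition}

\begin{proof}
Put $\la=\la_n(0)$, and let $D_\beta$ be the multiplication by $l_1+\beta l_2$.

\emph{Step 1: a first localized vector.} On each fiber, the eigenfunction $f$ satisfies $(D-\la_n(\theta))f=\Pi(w_\theta f)$. Applying powers of $D-\la_n(\theta)$ and using Leibniz's rule, we obtain by induction
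\begin{equation}\label{eq:Dloc}
\|(D_\beta-\la)^i\,\Pb_n\|\le C_i,\qquad i\ge0 .
\end{equation}
By \S\ref{ss:floquet}, over $q$ consecutive rows the sum of the entries $\Pb_n(l,l)$ is $1$, and the sum of $(l_1+\beta l_2-\la)^2\Pb_n(l,l)$ is bounded. So half of the trace is carried by at most $Cq$ sites, and $\Pb_n(l,l)\ge c/q$ for some $l$. Let $F$ be the normalization of $\Pb_ne^{il\cdot\Theta}$. Let $n_*$ be a median of the distribution of $K$ in the state $F$, and put
\[
t(R):=\|\one_{|K-n_*|>R}F\| .
\]
By \eqref{eq:Pdecay}, $\|e^{c|K-l_2|/\ell_J}F\|\le C\sqrt q$. Hence $|n_*-l_2|\le C\ell_J\log q$ and $t(R)\le q^Ce^{-cR/\ell_J}$. For large $J$, it follows that
\begin{equation}\label{eq:tail}
t(R)\le R^{-s-2}
\end{equation}
for all $R\ge q^{2\eps}$.

\emph{Step 2: descent through the scales.} We claim that \eqref{eq:tail} holds for all $R\ge R_0$, with $R_0$ independent of $J$ and $n$. Let $R_0\ge\max(2,q_0^{2\eps})$ be large and $R_0\le R<q^{2\eps}$. By descending induction, we may assume \eqref{eq:tail} for all radii at least $2R$. Choose $j<J$ with $q_j^{2\eps}\le R<q_{j+1}^{2\eps}$, and put $\rho=\sqrt{q_j}$. As $R<q_j^{4b\eps}$, we have
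\[
\rho\ge R^{s+3}\ge2R,\qquad\text{and hence}\qquad t(\rho)\le\rho^{-3}.
\]
Let $\chi=\one_{|K-n_*|\le2\rho}$. By Lemma~\ref{lem:rows}(a), we can choose the phase of $H_j$ so that its rows agree with those of $H_J$ over the support of $\chi$. With $E=\la+(\beta_j-\beta)n_*$,
\[
(H_j-E)\chi F=\chi(H_J-\la)F+(\beta_j-\beta)(K-n_*)\chi F+ZF,
\]
where $Z$ has kernel $\chi(l)\widehat{U_{\ell_J}}(l-l')-\widehat{U_{\ell_j}}(l-l')\chi(l')$.

The first term is $O(\rho^{-3})$ by \eqref{eq:flat}. The second is at most $2\rho q_j^{-2}=2\rho^{-3}$. In the third, replacing both truncations by $U$ costs $O(\rho^{-3})$, because $U$ is smooth and $\ell_j,\ell_J\ge q_j^\eps$. The resulting commutator contributes at most $Ct(\rho)$ on the rows $|K-n_*|>\rho$. On the remaining rows it involves only modes of $U$ of size at least $\rho$, so it contributes $O(\rho^{-3})$.

Thus Lemma~\ref{lem:rigid} applies to $\chi F/\|\chi F\|$ with $\eta=C/\rho$. We obtain
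\[
t(R)\le t(2\rho)+C\bigl(\rho^{-1}+e^{-cq_j^\eps}\bigr)\le C\rho^{-1}\le CR^{-s-3}.
\]
This proves the claim if $R_0\ge C$.

Choose $k^*\in\Z^2$ with $k_2^*=n_*$ and $|k_1^*+\beta n_*-\la|\le1$. By \eqref{eq:Dloc} and \eqref{eq:tail}, $\sum_l\jp{l-k^*}^{2s+3}|\widehat F(l)|^2\le C$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:kstar}
\sum_l\jp{l-k^*}^s|\widehat F(l)|\le C .
\end{equation}

\emph{Step 3: the lower bound.} By \eqref{eq:kstar}, $|F|^2$ is bounded in $C^1(\T^2)$. Its mean is $1$, so $|F|^2\ge\frac34$ on a ball of fixed radius. Let $|F|$ attain its minimum at $\Theta_0$, and suppose that $|F(\Theta_0)|^2\le\frac12$. The linear flow of slope $\alpha$ is minimal and $\beta_J\to\alpha$. So there is a fixed $Y$ such that, for large $J$, the segment $\Theta_0+y(1,\beta)$, $1\le y\le Y$, spends a time at least $c$ in that ball.

By continuity, the restriction of $F$ to every leaf belongs to the corresponding eigenspace $\Ran P_n(\theta)$. Apply \eqref{eq:harnack}, which is homogeneous, on the leaf through $\Theta_0$. The left side is at least $c/(4Y^2)$. The right side is at most $2\pi|F(\Theta_0)|\,\|\widehat U\|_{\ell^1}\|\widehat F\|_{\ell^1}$. Hence $\min|F|\ge c$.

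\emph{Step 4: the center.} The function $F$ is homotopic to $e^{id\cdot\Theta}$ for a unique $d\in\Z^2$. Since $e^{-ik^*\cdot\Theta}F$ has bounded gradient and modulus at least $c$, we have $|d-k^*|\le C$. So \eqref{eq:kstar} holds with $d$ in place of $k^*$. The winding number of $F$ along a leaf is $qd_1+pd_2$, and it equals $n$ by Lemma~\ref{lem:wind}. Hence $k-d$ is a multiple of $(-p,q)$. Applying the corresponding power of $\mathcal T$ to $F$ completes the proof.
\end{proof}

\subsection{The matrix of the backward shift}\label{ss:matrix}

We now keep a single fiber, that of the $2\pi q$-periodic potential
\[
u_J(x):=U_{\ell_J}(x,\beta x).
\]
Let $\la_n,\gamma_n,f_n$ be its spectral data. Put $[k]:=qk_1+pk_2$. For each $n\in\Z$, choose a shortest vector $k(n)\in\Z^2$ with $[k(n)]=n$, and set $\jp n_q:=\jp{k(n)}$. This weight is even and subadditive, and uniformly in $J$,
\begin{equation}\label{eq:weight}
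\jp{n+m}_q\le\jp n_q\jp m_q,\qquad\sum_n\jp n_q^{-3}\le C,\qquad c\jp n_q^{-a}\le h|n|\le C\jp n_q\quad(n\ne0).
\end{equation}
Only the lower bound needs a comment. Let $k=k(n)$. If $|k|>q$, then $h|n|\ge1/|k|$. If $|k|\le q$, then $|\xi_k|\le h|n|+|k|q^{-2}\le2h|n|$, and \eqref{eq:dio} applies.

Restrict the function $F$ of Proposition~\ref{prop:ULE} to the leaf $\theta=0$ and normalize it. This gives $f_n$ up to a phase, and so
\begin{equation}\label{eq:fn}
\sum_m\jp{m-n}_q^s\,|\widehat{f_n}(m)|\le C,\qquad n\ge0 .
\end{equation}
As in \cite{Bad,GK}, we express the potential, the constant function and the backward shift in the eigenbasis:
\[
X_n:=\ip{u_J}{f_n},\qquad Y_n:=\ip1{f_n},\qquad A_{nm}:=\ip{S^*f_m}{f_{n-1}}\quad(n\ge1).
\]

\begin{corollary}[Summability of the spectral data]\label{cor:matrix}
One has $|X_n|+|Y_n|\le C\jp n_q^{-s}$, $\ \gamma_n\le C\jp n_q^{-2s}$, $\ |A_{nn}|\le1$, and
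\[
|A_{nm}|\le C\jp n_q^{a-s}\jp m_q^{a-s}\qquad\text{for }n\ne m .
\]
\end{corollary}

\begin{proof}
Since $\sum_m\jp m_q^s|\widehat{u_J}(m)|\le C$, estimate \eqref{eq:fn} bounds $X_n$, $Y_n$ and $\ip{Sf_{n-1}}{u_J}$ by $C\jp n_q^{-s}$. For $n\ne m$, \eqref{eq:sep} and \eqref{eq:weight} give
\[
|\la_m-\la_{n-1}-h|\ge h|n-m|\ge c\jp n_q^{-a}\jp m_q^{-a}.
\]
The bound on $A_{nm}$ now follows from \eqref{eq:cauchy}. As $\sum_m|A_{nm}|^2=1$, we have $|A_{nn}|\le1$ always, and $|A_{nn}|\ge\frac12$ once $\jp n_q$ is large. For these $n$, \eqref{eq:cauchy} with $m=n$ bounds $\gamma_n$. For the others, use $\gamma_n\le2\|u_J\|_{L^\infty}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ss:proofA}

Fix $k\in\Z^2$ and let $J\to\infty$. Then $h[k]\to\xi_k$. For large $J$ we have $k([k])=k$, and $[k]\ge0$ if and only if $k\in\Gamma$. We may therefore index sums over $n$ by $k(n)\in\Z^2$ and pass to the limit by dominated convergence.

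By a diagonal argument, there is a subsequence along which, for every $k\in\Gamma$, the function $F$ of Proposition~\ref{prop:ULE} converges to some $F_k$ in the norm $\|\widehat F\|_{\ell^1}$. We also arrange that $\la_{[k]}\to\la(k)$ and, for $k\neq0$, that $\gamma_{[k]}\to\gamma(k)$.

The limits $F_k$ belong to $L^2_+(\T^2)$, satisfy \eqref{eq:ULE}, and are homotopic to $e^{ik\cdot\Theta}$. They are orthonormal, since distinct $k$ eventually belong to distinct bands. By \eqref{eq:flat}, $\|(H_J-\la_{[k]})F\|\to0$. Passing to the limit in each Fourier coefficient gives $\mathcal L_UF_k=\la(k)F_k$.

For $k,l\in\Gamma$, \eqref{eq:ULE} shows that $|\widehat{f_{[k]}}([l])|\to|\widehat{F_k}(l)|$. By \eqref{eq:fn}, the identity $\sum_n|\widehat{f_n}([l])|^2=1$ becomes $\sum_{k\in\Gamma}|\widehat{F_k}(l)|^2=1$ in the limit. So the closed span of the $F_k$ contains every $e^{il\cdot\Theta}$ with $l\in\Gamma$, and the system is complete.

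Proposition~\ref{prop:GK} and Corollary~\ref{cor:matrix} give \eqref{eq:lambda}, with $0\le\gamma(l)\le C\jp l^{-2s}$. In particular, the eigenvalues are simple. Hence $F_k$ is determined up to a phase by its homotopy class, and $\gamma(k)=\la(k)-\sup_{0\le\xi_l<\xi_k}\la(l)$. These objects therefore do not depend on $s$. As $s$ is arbitrary, the theorem follows.\qed

\section{Almost periodicity of the flow}\label{S:6}

Fix an integer $N\ge6$, and put $\sigma=4N+4$ and $s=\sigma+a+3$. We keep the notation of \S\ref{ss:matrix} for this $s$. Let $u_J(t)$ be the periodic solution with datum $u_J$, and let $M_t$ and $\W_t$ be as in Theorem~\ref{thm:G}. All constants below are independent of $J$ and $t$. The periodic frequencies are
\begin{equation}\label{eq:Omegan}
\Omega_n:=\sum_{j=0}^{n-1}h(2\la_j+h)=(hn)^2-2\widehat U(0)\,hn-2\sum_{m\ge1}\min(hn,hm)\,\gamma_m .
\end{equation}

\subsection{The path expansion}

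By definition,
\[
M_tf_m=\sum_{n\ge1}A_{nm}\,e^{it(\Omega_n-\Omega_{n-1})}f_{n-1}.
\]
Call the term $n=m$ a \emph{regular step}, and the other terms \emph{jumps}. In the expansion of $M_t^m$, a term with $r$ jumps is described by a \emph{path}
\[
\pi=(n_0,m_0,n_1,m_1,\dots,n_r,m_r).
\]
It starts at $n_0$ and descends by regular steps to $m_0\le n_0$. For $i=1,\dots,r$, it then jumps from $m_{i-1}$ to $n_i-1$, where $n_i\ne m_{i-1}$, and descends by regular steps to $m_i<n_i$. Its length and its frequency are
\[
|\pi|=\sum_{i=0}^r(n_i-m_i),\qquad\Omega_\pi=\sum_{i=0}^r(\Omega_{n_i}-\Omega_{m_i}).
\]
Its amplitude $A_\pi$ is the product of the entries of $A$ that it uses, and does not depend on $t$.

\begin{lemma}[Convergence of the expansion]\label{lem:path}
There is a constant $B$ such that, for all $m,n,n'\ge0$,
\begin{equation}\label{eq:LR}
|\ip{M_t^mf_n}{f_{n'}}|\le Ce^{Bhm}\jp{n-n'-m}_q^{-\sigma}.
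\end{equation}
Moreover,
\begin{equation}\label{eq:series}
\widehat{u_J}(t,m)=\sum_{|\pi|=m}X_{n_0}\overline{Y_{m_r}}\,A_\pi\,e^{it\Omega_\pi}.
\end{equation}
If each entry $n$ of $\pi$ is labeled by $k(n)$, the terms of \eqref{eq:series} are bounded by $e^{Bhm}$ times a summable function on $\bigsqcup_{r\ge0}(\Z^2)^{2r+2}$ that does not depend on $J$.
\end{lemma}

\begin{proof}
If $r=0$, then $|A_\pi|\le1$ and $n_0-m_0=m$. Let $r\ge1$ and $|\pi|=m$. We have
\[
n_0-m_r-m=\sum_{i=1}^r(m_{i-1}-n_i),\qquad hm\ge\sum_{i=1}^{r-1}h(n_i-m_i)\ge c\sum_{i=1}^{r-1}\jp{n_i}_q^{-a}\jp{m_i}_q^{-a},
\]
by \eqref{eq:weight}. Regular steps contribute factors of modulus at most $1$. So Corollary~\ref{cor:matrix} gives, for any $B>0$,
\begin{equation}\label{eq:major}
|A_\pi|\le\frac{C\,e^{Bhm}}{\jp{n_0-m_r-m}_q^{\sigma}\,\jp{m_0}_q^3\,\jp{n_r}_q^3}\ \prod_{i=1}^{r-1}\mu_B\bigl(k(n_i),k(m_i)\bigr),
\end{equation}
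where
\[
\mu_B(k,l):=C\jp k^{-3}\jp l^{-3}\exp\bigl(-cB\jp k^{-a}\jp l^{-a}\bigr)
\]
and $C,c$ do not depend on $B$. By dominated convergence, we can fix $B$ so that $\sum_{k,l\in\Z^2}\mu_B(k,l)\le\frac12$. Summing \eqref{eq:major} over the inner entries of $\pi$ and over $r$ gives \eqref{eq:LR}.

By Theorem~\ref{thm:G}, $\widehat{u_J}(t,m)=\ip{M_t^m\Pi u_J}1$, which is \eqref{eq:series}. The last assertion follows from \eqref{eq:major} and the bounds on $X$ and $Y$.
\end{proof}

The eigenfunctions of $L_{u_J(t)}$ are $f_n(t):=\W_tf_n$. By Theorem~\ref{thm:G}, \eqref{eq:LR} and the decay of $Y$,
\begin{equation}\label{eq:low}
|\widehat{f_n(t)}(m)|=|\ip{M_t^mf_n}1|\le C\jp{n-m}_q^{-\sigma},\qquad0\le m\le q .
\end{equation}

\subsection{Bounds uniform in time}

The factor $e^{Bhm}$ in Lemma~\ref{lem:path} is too large at high frequencies. We remove it in two steps.

\begin{lemma}[Derivatives in $x$]\label{lem:long}
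One has $\|D^ju_J(t)\|_{L^2}\le C$ for $0\le j\le4N$.
\end{lemma}

\begin{proof}
Write $u=u_J(t)$ and $L=L_u$, and let $\mathcal E$ be the span of the modes $0\le m\le q$. For such $m$ we have $|\la_n|\le C\jp{n-m}_q$. Hence \eqref{eq:low} and Schur's test give
\begin{equation}\label{eq:LE}
\|L^i\phi\|\le C\|\phi\|,\qquad\phi\in\mathcal E,\quad0\le i\le4N+1 .
\end{equation}
For a function $g$, put $\|g\|_*:=\sup\{\|g\phi\|:\phi\in\mathcal E,\ \|\phi\|=1\}$. Splitting $f$ into unit frequency intervals and modulating each piece, we get, for every $\eta>0$,
\begin{equation}\label{eq:mult}
\|gf\|\le\|g\|_*\sum_{i\in\Z}\|\one_{[i,i+1)}(D)f\|\le\|g\|_*\bigl(\eta\|Df\|+C_\eta\|f\|\bigr).
\end{equation}

We show by induction on $j\le4N$ that $\|D^ju\|_*\le C$. The lemma then follows by taking $\phi=1$. Assume the bound for all orders less than $j$. For smooth $f\in L^2_+$ and $i<j$, Leibniz's rule and \eqref{eq:mult} yield
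\[
\|D^{i+1}f\|\le\|D^iLf\|+\tfrac12\|D^{i+1}f\|+C\|f\|_{H^i}.
\]
Therefore $\|f\|_{H^j}\le C\sum_{i\le j}\|L^if\|$, which is also trivially true for $j=0$. Apply this to $f=\Pi(u\phi)=D\phi-L\phi$, with $\phi\in\mathcal E$. By \eqref{eq:LE}, we get $\|\Pi(u\phi)\|_{H^j}\le C\|\phi\|$.

The function $\tilde\phi=e^{ix}\bar\phi$ also belongs to $\mathcal E$. Since $u$ is real, the complex conjugate of $(1-\Pi)(u\phi)$ is $e^{-ix}\one_{(1,\infty)}(D)(u\tilde\phi)$. Hence $\|u\phi\|_{H^j}\le C\|\phi\|$ for all $\phi\in\mathcal E$. Finally,
\[
(D^ju)\phi=\sum_{i=0}^j(-1)^i\binom jiD^{j-i}(uD^i\phi),
\]
and $D$ is a contraction on $\mathcal E$. This proves $\|D^ju\|_*\le C$.
\end{proof}

\begin{proposition}[Regularity on the hull]\label{prop:bound}
One has $|\widehat{u_J}(t,m)|\le C\jp m_q^{-N}$ for all $m\in\Z$ and $t\in\R$.
\end{proposition}

\begin{proof}
The operator $G=M_t^q$ is a contraction. As $\jp q_q\le2$, \eqref{eq:LR} gives $|\ip{Gf_n}{f_{n'}}|\le C\jp{n-n'}_q^{-\sigma}$. Let $\varrho$ be the diagonal operator $\varrho f_n=\jp n_qf_n$. Since $|\jp n_q-\jp{n'}_q|\le\jp{n-n'}_q$, Schur's test bounds the iterated commutators $\operatorname{ad}_\varrho^iG$ for $i\le2N$. Leibniz's rule and $\|G\|\le1$ then give $\|\operatorname{ad}_\varrho^i(G^j)\|\le C(1+j)^i$ for all $j\ge0$. By the decay of $X$,
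\[
\|\varrho^{2N}G^j\Pi u_J\|\le C(1+j)^{2N}.
\]
Write $m\ge0$ as $jq+m'$, with $0\le m'<q$. By \eqref{eq:low},
\[
|\widehat{u_J}(t,m)|=\Bigl|\sum_n\ip{G^j\Pi u_J}{f_n}\ip{M_t^{m'}f_n}1\Bigr|\le C(1+j)^{2N}\jp{m'}_q^{-2N}\le C(1+j)^{4N}\jp m_q^{-2N}.
\]
Lemma~\ref{lem:long} gives $|\widehat{u_J}(t,m)|\le C(1+j)^{-4N}$. Take the geometric mean of these two bounds. Negative $m$ follow by conjugation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{ss:proofB}

\emph{Existence.} The periodic solutions satisfy
\[
\p_t\widehat{u_J}(t,m)=ihm\Bigl(h|m|\,\widehat{u_J}(t,m)-\sum_n\widehat{u_J}(t,n)\,\widehat{u_J}(t,m-n)\Bigr).
\]
By Proposition~\ref{prop:bound}, for fixed $k\in\Z^2$ the functions $t\mapsto\widehat{u_J}(t,[k])$ are uniformly bounded and uniformly Lipschitz. Along a further subsequence of the one in \S\ref{ss:proofA}, they converge locally uniformly, for every $k$, to limits $\widehat\U(t,k)$ with
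\begin{equation}\label{eq:final}
\sup_{t\in\R}|\widehat\U(t,k)|\le C\jp k^{-N}.
\end{equation}
Dominated convergence applies to the quadratic term. So $\U\in C(\R;H^3(\T^2))$ is a real solution of \eqref{eq:hull}. Since $\widehat{u_J}(0,[k])=\sum_{[l]=[k]}\widehat{U_{\ell_J}}(l)\to\widehat U(k)$, its datum is $U$.

\emph{Uniqueness.} If $\U_1$ and $\U_2$ are two real solutions in $C(\R;H^3)$, then
\[
\frac d{dt}\|\U_1-\U_2\|_{L^2}^2=-\int_{\T^2}\p_\omega(\U_1+\U_2)\,(\U_1-\U_2)^2,
\]
and Gronwall's lemma applies. In particular, $\U$ does not depend on $N$, and \eqref{eq:final} holds for every $N$.

\emph{Proof of \textup{(ii)}.} As $\U$ is real, we may assume $k\in\Gamma$. Consider \eqref{eq:series} with $m=[k]$, for which $hm$ stays bounded. Index its terms by tuples $(k^0,l^0,\dots,k^r,l^r)$ of lattice vectors, as in Lemma~\ref{lem:path}, and assign the coefficient $0$ to tuples that do not label a path of length $m$. A tuple with an entry outside $\Gamma$ has coefficient $0$ for large $J$. After one more diagonal extraction, every coefficient converges. By \eqref{eq:Omegan} and Corollary~\ref{cor:matrix}, the frequency of a tuple with entries in $\Gamma$ converges to $\sum_i\bigl(\Omega(k^i)-\Omega(l^i)\bigr)$. The summable majorant of Lemma~\ref{lem:path} allows us to pass to the limit for each $t$. This proves (ii).

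\emph{Proof of \textup{(i)}.} By (ii), each partial Fourier sum $\sum_{|k|\le R}\widehat\U(t,k)e^{ik\cdot\Theta}$ is almost periodic with values in $H^s(\T^2)$, for any $s$. By \eqref{eq:final}, these sums converge to $\U(t)$ in $H^s(\T^2)$, uniformly in $t\in\R$. A uniform limit of almost periodic functions is almost periodic, and such a function has precompact range.\qed

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Theorem~\ref{thm:B}(ii) and \eqref{eq:final}, the function $u(t,x)=\U(t,\omega x)$ is a uniform limit on $\R^2$ of trigonometric polynomials in $(t,x)$. By \eqref{eq:hull} and Theorem~\ref{thm:B}(i), each derivative $\p_t^i\p_\omega^j\U$ is almost periodic with values in every $H^s(\T^2)$, so the same is true of the derivatives of $u$. Finally, the vector $(1,\sqrt2)$ satisfies \eqref{eq:dio} with $a=1$.
\end{proof}

\end{document}
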